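\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Schwarzschild conformal infinity]{Poincar\'e-Einstein manifolds with Schwarzschild conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Riemannian Schwarzschild metric is the conformal infinity of a complete Einstein metric on $\R^5$ whose sectional curvatures tend to $-1$ at infinity. This establishes the existence of a black droplet, for which Figueras, Lucietti and Wiseman gave numerical evidence in 2011. It also shows that the rigidity known for flat conformal infinity does not extend to Ricci-flat conformal infinity. The proof rests on a system of inequalities for the Weyl tensor which is preserved under deformation and implies a universal curvature bound. The same method fills a large explicit class of conformal structures on $S^2\times S^2$.
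\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main theorems}
Let $\overline X^{n+1}$ be a manifold with interior $X$ and boundary $M$, which need not be compact. A complete metric $g$ on $X$ is \emph{Poincar\'e-Einstein} if $Ric_g=-ng$ and $x^2g$ extends to a metric on $\overline X$ for a boundary defining function $x$. The conformal class induced on $M$ is the \emph{conformal infinity}, and $g$ is a \emph{filling} of it.

Lee and Wang \cite{LW} proved that a filling of flat $\R^n$ is hyperbolic, provided it has an adapted compactification with non-negative scalar curvature and small quadratic curvature decay. They also stressed how little is known globally when $M$ is not compact. The flat case has since advanced quickly. Chang and Ge \cite{CG1,CG2} proved further Liouville theorems, and for $n=3$ all auxiliary hypotheses were removed in \cite{MWYZ}. As a consequence, every conformal class of positive Yamabe type on $S^3$ has a filling.

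This paper concerns the next case, in which the boundary metric $h$ is complete and Ricci-flat. There is always the filling $x^{-2}(dx^2+h)$. It is hyperbolic when $h$ is flat, and otherwise its curvature blows up as $x\to\infty$. Rigidity would say that there is no other filling. Existence theory asks instead for a filling with bounded curvature. The basic test case is the Schwarzschild metric on $\R^2\times S^2$,
$$h_S=\Big(1-\frac{2m}r\Big)d\tau^2+\Big(1-\frac{2m}r\Big)^{-1}dr^2+r^2g_{S^2},\qquad \tau\in\R/8\pi m\mathbb Z .$$

In physics the warped product over $h_S$ is called the black string \cite{CHR}. A filling in which the horizon closes off at finite depth is called a \emph{black droplet} \cite{HMR1}. Whether one exists was a matter of controversy, because it is tied to the conjecture that large static black holes cannot exist in the Randall-Sundrum model \cite{Ta,EFK}. Figueras, Lucietti and Wiseman \cite{FLW} found a droplet numerically. To our knowledge, no proof of existence has been given.

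For a surface $(S,\gamma)$ define a model metric on $S\times\R^3$ by
\begin{equation}\label{model}
\bar g_\gamma=\frac{db^2}{1+b^2}+(1+b^2)\gamma+b^2g_{S^2},
\end{equation}
where $b$ is the radial coordinate of $\R^3$. Its conformal infinity is $[\gamma+g_{S^2}]$, and it is hyperbolic where $\gamma$ has curvature $-1$. Write $r^{-2}h_S=\gamma_S+g_{S^2}$. Then $(\R^2,\gamma_S)$ is a surface of revolution whose end is asymptotic to a hyperbolic cusp. Let $G=O(2)\times O(3)$, and let $W$ denote the Weyl tensor.

\begin{theorem}\label{thm:main}
There is a complete $G$-invariant metric $g$ on $X=\R^2\times\R^3$ with $Ric_g=-4g$ and the following properties.

(1) It is Poincar\'e-Einstein, with a smooth compactification and with conformal infinity $(\R^2\times S^2,[h_S])$.

(2) If $b$ is the radius of the $O(3)$-orbits, then $|W|\le C(1+b^2)^{-1}$. Moreover $|W|\to0$ along every sequence that leaves all compact subsets of $X$.

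(3) It is equivariantly bi-Lipschitz to $\bar g_{\gamma_S}$.
\end{theorem}

The metric is static. Its Lorentzian counterpart is a vacuum spacetime with negative cosmological constant and a single non-degenerate horizon. This horizon is a copy of $\R^3$ which meets the conformal boundary along the Schwarzschild horizon. Properties (2) and (3) are the sense in which the far region approaches the Poincar\'e patch of anti-de Sitter space.

We obtain $g$ as a limit of fillings of compact manifolds. Let $\gamma$ be an $O(2)$-invariant metric on $S=S^2$ with Gauss curvature $K$. We call $\gamma$ \emph{admissible} if
\begin{equation}\label{adm}
2\nabla^2K<(1-K^2)\gamma\qquad\text{and}\qquad K<2 .
\end{equation}

\begin{theorem}\label{thm:compact}
If $\gamma$ is admissible, then $(S\times S^2,[\gamma+g_{S^2}])$ has a $G$-invariant Poincar\'e-Einstein filling on $S\times\R^3$. It satisfies $|W|\le C(1+b^2)^{-1}$ with a universal constant $C$.
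\end{theorem}

The surface $\gamma_S$ lies on the boundary of the condition \eqref{adm}: it satisfies $2\nabla^2K=(1-K^2)\gamma_S$ and $\max K=2$.

We do not prove that the droplet is unique, so we do not formally identify it with the numerical solution. Nor do we carry out the further perturbation that leads from a droplet to Randall-Sundrum black holes \cite{FW}.

\subsection{Related results and method of proof}
Explicit droplets are known when $n=3$, where they come from the C-metric \cite{HMR2}. In higher dimensions there are numerical solutions \cite{FLW,ACPY,SW} and formal expansions in the inverse dimension \cite{ESSTT}. The rigorous constructions of five-dimensional fillings that we know of use the implicit function theorem \cite{GL,Bi,Le}, gluing, or ordinary differential equations \cite{Bo2}. The Schwarzschild problem has no small parameter, and it is a partial differential equation in two variables.

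We use the continuity scheme of Anderson \cite{An}. In dimension five this scheme meets a real obstacle. Curvature can concentrate along the Ricci-flat cone over $S^2\times S^2$, as B\"ohm \cite{Bo1} and Kol \cite{Kol} observed. In our setting it could also concentrate along a long, thin black string.

The new ingredient is a class of solutions in which neither can happen. We single out three components $U,F,Y$ of the Weyl tensor and show that the inequalities $U,F,Y>0$ persist along continuous families. The idea of preserving curvature inequalities by the maximum principle is Hamilton's \cite{Ha}. Here the pair $(U,F)$ satisfies an elliptic system whose boundary data are the eigenvalues of $(1-K^2)\gamma-2\nabla^2K$. This explains \eqref{adm}.

Both $U$ and $F$ vanish on the string and on the cone. If a sequence in our class approached one of these models, then $U+F$ would be a positive supersolution of a certain operator on larger and larger pieces of the model. This is impossible because both models are unstable. The computation is a version of the negative mode of Schwarzschild \cite{GPY} and of the oscillation found by B\"ohm. The resulting curvature bound does not depend on $\gamma$, which allows us to pass to a non-compact limit.

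\subsection{Organization of the paper}
Section 2 recalls the deformation theory and states the curvature equations. Section 3 proves the curvature bound and controls the metric on the level sets of $b$. Section 4 shows that the inequalities propagate along families, and finds a starting point for the continuation. The theorems are proved in Section 5. Appendix A derives the curvature equations.

\section{Preliminaries}

\subsection{Regularity and deformation of fillings}
From now on $n=4$. We write $C^{k,\alpha}_\delta$ for the usual weighted H\"older space of tensors which, together with their covariant derivatives, are $O(x^\delta)$ in the norm of $g$. We use two known results.

\smallskip
(R) \emph{Boundary regularity} \cite{BH}; see also \cite{CDLS,FG}. Suppose that $g$ is Einstein near an open piece of the boundary, and that $g-x^{-2}(dx^2+h)\in C^{1,\alpha}_\delta$ with $h$ smooth and $\delta>0$. After a diffeomorphism which is the identity at infinity, $g=x^{-2}(dx^2+h_x)$, with a polyhomogeneous expansion
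$$h_x=h-x^2P_h+x^4\log x\,\mathcal O_h+x^4h_4+O(x^6\log x).$$
Here $P_h$ is the Schouten tensor and $\mathcal O_h$ is a multiple of the Bach tensor. If $\mathcal O_h=0$, then $h_x$ is smooth up to $x=0$.

\smallskip
(D) \emph{Gauge and Fredholm theory} \cite{GL,Bi,Le}. Let $g$ be Poincar\'e-Einstein with compact boundary, and let $0<\delta<4$. Then $\Delta_E=\nabla^*\nabla-2\mathring R:C^{k+2,\alpha}_\delta\to C^{k,\alpha}_\delta$ is Fredholm of index zero, and its kernel is its $L^2$ kernel. Near $g$, the harmonic map gauge is a slice for the diffeomorphisms that are the identity at infinity. In this gauge the Einstein equation is equivalent to an elliptic equation whose linearization at $g$ is $\frac12\Delta_E$. In particular, if the kernel is trivial, then $g$ is isolated among the fillings of its conformal infinity.

\smallskip
An \emph{invariant filling} of $\gamma$ is a $G$-invariant Einstein metric $g$ on $S\times\R^3$ with $g-\bar g_\gamma\in C^{2,\alpha}_\delta$ for some $\delta>0$. We identify two fillings if they differ by an equivariant diffeomorphism which is the identity at infinity. A filling is \emph{regular} if $\Delta_E$ has no $G$-invariant kernel.

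Let $\gamma_t$ be a path of invariant metrics, polynomial in $t$, and put $h_t=\gamma_t+g_{S^2}$. Let $\cE$ be the space of pairs $(t,g)$, where $g$ is an invariant filling of $\gamma_t$. Convergence in $\cE$ means convergence of $t$ and, for suitable representatives, of $g-\bar g_{\gamma_t}$ in $C^{2,\alpha}_\delta$ for some $\delta>0$.

\begin{lemma}\label{lem:chart}
Let $(t_0,g)\in\cE$, and let $E$ be the invariant kernel of $\Delta_E$.

(1) Near $(t_0,g)$, the space $\cE$ is homeomorphic to the zero set of a real analytic map $\Theta:\R\times E\to E$ defined near $(t_0,0)$. The regular fillings are the zeros at which $\partial_E\Theta$ is invertible.

(2) The nearby fillings have representatives whose difference from $x^{-2}(dx^2+h_t-x^2P_{h_t})$ is uniformly bounded in $C^{2,\alpha}_3$ on a fixed collar.
\end{lemma}

\begin{proof}
Put $g$ in the form (R). For a cutoff $\psi$ equal to $1$ near infinity, let
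$$g_t=g+\psi x^{-2}\big(h_t-x^2P_{h_t}-h_{t_0}+x^2P_{h_{t_0}}\big).$$
Then $Ric_{g_t}+4g_t=O(x^4\log x)$. So the equation in the gauge defined by $g_t$ is an analytic equation for $t$ and an invariant tensor in $C^{2,\alpha}_\delta$, for any $\delta\in(0,3]$. Lyapunov-Schmidt reduction gives $\Theta$. The reduction has a locally unique solution in each of these spaces, so the solutions found for $\delta=3$ are all of the solutions for smaller $\delta$. This gives (2).

Finally, distinct solutions are inequivalent. An isometry between two of them which is the identity at infinity preserves geodesic normal coordinates. It is therefore close to the identity in the weighted norm, and there the gauge is unique.
\end{proof}

\subsection{Curvature of invariant metrics}
A $G$-invariant metric on $S\times\R^3$ has the form
$$g=\sigma+a^2d\tau^2+b^2g_{S^2},\qquad\tau\in\R/2\pi\mathbb Z,$$
where $\sigma$ is a metric on the orbit space $\Sigma$. This is a half-strip with three geodesic sides meeting at right angles. Two of them are the \emph{horizons} $\{a=0\}$, and the third is the \emph{axis} $\{b=0\}$.

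We allow $Ric_g=-4\kappa g$ with $\kappa\ge0$; except in blow-up arguments, $\kappa=1$. On $(\Sigma,\sigma)$ define
\begin{gather*}
A=\nabla\log a,\quad B=\nabla\log b,\quad \cV=\kappa\sigma-\frac{\nabla^2a}a,\quad \cW=\kappa\sigma-\frac{\nabla^2b}b,\\
U=-\kappa-K_\sigma,\quad Z=A\cdot B-\kappa,\quad Y=\kappa+b^{-2}-|B|^2,\quad \eta=b^2Y .
\end{gather*}
Let $w_1\ge w_2$ be the eigenvalues of $\cW$, with orthonormal eigenvectors $e_1,e_2$, and set
$$F=2w_1-U .$$
Subscripts $1,2$ denote components in this frame. The Einstein equation says that $\cV=U\sigma-2\cW$, $\tr\cV=2Z$ and $\tr\cW=Z-Y$. Hence
\begin{equation}\label{alg}
2Z=U+Y,\quad w_1=\tfrac12(F+U),\quad w_2=-\tfrac12(F+Y),\quad \cV=\diag(-F,F+2Z).
\end{equation}
Let $e_\tau$ be the unit vector along the circle, and let $\theta$ stand for unit vectors tangent to $S^2$. The Weyl operator is diagonal in the resulting frame, with entries
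\begin{gather*}
W_{12}=-U,\quad W_{1\tau}=-F,\quad W_{2\tau}=F+2Z,\\
W_{i\theta}=w_i,\quad W_{\tau\theta}=-Z,\quad W_{\theta\theta'}=Y .
\end{gather*}

On a horizon, symmetry shows that $\cW$ has normal eigenvalue $-Z$ and hence tangential eigenvalue $U$. On the axis the normal eigenvalue is $Y$ and the tangential one is $-U$, which forces $Y=Z=U$. So if $U,Y>0$, then
\begin{equation}\label{bdry}
F=U\ \text{ on the horizons},\qquad F=U=Y=Z\ \text{ on the axis},
\end{equation}
and $e_1$ is tangent to the horizons.

Let $L=\Delta+(A+2B)\cdot\nabla$, which is the Laplacian of $g$ acting on invariant functions. Put $T=2\cW+Y\sigma=\diag(F+2Z,-F)$.

\begin{lemma}\label{lem:eqs}
We have
\begin{align}
&\nabla Y=2(\cW-Y)B,\qquad\nabla\eta=2b^2\cW B,\label{dY}\\
&\nabla U=-T(A-B)-U(A+3B),\label{dU}\\
&LY+2B\cdot\nabla Y+8\kappa Y+2Y^2+2(w_1^2+w_2^2+Z^2)=0,\label{eqY}\\
&LU+2(A+B)\cdot\nabla U+(16\kappa+10Z-3U)U+3F(F+2Z)=0.\label{eqU}
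\end{align}
Where $w_1-w_2=F+Z>0$, write $\nabla e_1=\varpi\otimes e_2$ and
$$z=\nabla F+4FB_1e_1+(F-U)A_2e_2 .$$
Then
\begin{equation}\label{conn}
z=2(F+Z)\big((B_1-\varpi_2)e_1+\varpi_1e_2\big),
\end{equation}
\begin{multline}\label{eqF}
LF+4B_1\partial_1F+8(\kappa+B_1^2)F+2Z(F+3U)\\
+2(U-F)(F+A_2^2)=\frac{|z|^2}{F+Z}.
\end{multline}
\end{lemma}

The proof is in Appendix A. We record two consequences. Since $TB=\nabla Y+3YB$, equation \eqref{dU} gives
\begin{equation}\label{flowU}
B\cdot\nabla U+(\kappa+Z+3|B|^2)U=-(A-B)\cdot(\nabla Y+3YB).
\end{equation}
Also, \eqref{eqY} is equivalent to
\begin{equation}\label{eqeta}
L\eta-2B\cdot\nabla\eta=2Y(1-\eta)-2b^2(w_1^2+w_2^2+Z^2).
\end{equation}

For positive integers $j,k$, the operator $\Delta+(jA+kB)\cdot\nabla$ is the Laplacian of the smooth metric $\sigma+a^2g_{S^j}+b^2g_{S^k}$. So the strong maximum principle applies to \eqref{eqY} and \eqref{eqU} at all points, including those on the horizons and the axis.

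\subsection{Behavior at infinity}
Admissibility implies $K>-1$, as one sees at a minimum of $K$. Let $e_\ell$ be the unit meridian direction on $S$.

\begin{lemma}\label{lem:exp}
Let $g$ be an invariant filling of an admissible $\gamma$. As $b\to\infty$ we have $|W|=O(b^{-2})$, $\eta\to\frac13(1+K)$, and
\begin{align*}
U&=\tfrac16\big(1-K^2-2\nabla^2K(e_\tau,e_\tau)+o(1)\big)b^{-4}\log b,\\
F&=\tfrac16\big(1-K^2-2\nabla^2K(e_\ell,e_\ell)+o(1)\big)b^{-4}\log b .
\end{align*}
In particular $U,F,Y>0$ near infinity.
\end{lemma}

\begin{proof}
By (R), $b=x^{-1}(1+O(x^2))$, and the components of $W$ are $x^2$ times those of the Weyl tensor of $\gamma+g_{S^2}$, up to $O(x^3)$. With $\eta_0=\frac13(1+K)$ this gives
\begin{equation}\label{lead}
Y=\eta_0b^{-2}+O(b^{-3}),\qquad \cW=-\tfrac12Y\,\Pi+O(b^{-3}),\qquad Z=\tfrac12Y+O(b^{-3}),
\end{equation}
where $\Pi$ is the projection onto $B^\perp$.

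The expansion of $\eta$ begins $\eta_0+\eta_1b^{-2}\log b+O(b^{-2})$. The terms of order $b^{-2}$ in \eqref{eqeta} give $-2\eta_1+\Delta_\gamma\eta_0=2\eta_0-3\eta_0^2$, that is,
$$-2\eta_1=\tfrac13(1-K^2-\Delta_\gamma K).$$
Let $\nu=B/|B|$. By \eqref{lead}, $w_1=\cW(\nu,\nu)+O(b^{-4})$. So \eqref{dY} gives
$$U+F=2w_1=-2\eta_1b^{-4}\log b+O(b^{-4}).$$

Next, $(A-B)\cdot B=Z+Y-b^{-2}$. Hence the right side of \eqref{flowU} equals
$$-b^{-2}(A-B)\cdot\nabla\eta-Y(A-B)\cdot B=-b^{-4}\big(\nabla^2\eta_0(e_\tau,e_\tau)+\tfrac32\eta_0^2-\eta_0+o(1)\big).$$
The left side is $B\cdot\nabla U+(4+O(b^{-2}))U$. Integrating along $B$ gives the formula for $U$, and subtracting gives the one for $F$.
\end{proof}

For admissible $\gamma$, let $\cC(\gamma)$ be the set of invariant fillings of $\gamma$ such that
$$U>0,\qquad F>0,\qquad Y>0\qquad\text{everywhere}.$$
For these metrics $Z>0$ and $w_1>0>w_2$. Moreover $|W|$ is comparable to $U+F+Y$, and to $w_1+|w_2|$.

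\section{Estimates on the level sets}

In this section $\gamma$ is admissible and $g\in\cC(\gamma)$. Constants are universal unless we say otherwise. We use the standard interior estimates for Einstein metrics, which bound the derivatives of $W$ linearly in terms of $\sup|W|$ on a ball where the curvature is bounded. They do not require a bound on the injectivity radius.

\subsection{Curvature away from the axis}

\begin{lemma}\label{lem:eta}
Along each horizon, oriented away from the axis, $b'>0$. Everywhere $0\le\eta\le\frac13(1+\max K)<1$.
\end{lemma}

\begin{proof}
On a horizon $\eta=1+b^2-b'^2$ and $\eta'=2bb'U$. Suppose that $b'$ has a zero. At the last zero $\eta>1$, and $\eta$ increases afterwards. This contradicts $\lim\eta<1$. So $b'>0$, and $\eta$ increases along the horizon to its limit.

In the interior of $\Sigma$ we have $A\cdot B>0$, so $B\ne0$. As $\cW$ is invertible, $\eta$ has no interior critical point by \eqref{dY}. Since $\eta=0$ on the axis, the bound follows.
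\end{proof}

\begin{lemma}\label{lem:decay}
We have $|W|\le Cb^{-2}$.
\end{lemma}

\begin{proof}
Let $\varrho=b/\sqrt{1+b^2}$. Since $Y>0$, we have $|B|\le\varrho^{-1}$ and $|\nabla\varrho|\le1$. Let $\varrho^2|W|$ attain its maximum at $p$, put $\Lambda=|W|(p)$, and suppose that $\varrho(p)^2\Lambda\ge1$. Then $|\nabla W|\le C\Lambda^{3/2}$ on the ball of radius $\varrho(p)/4$ about $p$.

Follow the geodesic from $p$ along the eigenvector of $\cW$ whose eigenvalue has the largest modulus, for a length $c\Lambda^{-1/2}$. Along it $|\cW|\ge c\Lambda$ in the tangent direction, with a fixed sign. Integrating $\nabla B=\sigma-\cW-B\otimes B$ gives $\Lambda^{1/2}\le C\varrho(p)^{-1}$. Hence $|W|\le C(1+b^{-2})$, which proves the lemma on $\{b\le1\}$.

Now let $M=\sup b^2|W|$, which is finite. On $\{b\ge1\}$ the first three derivatives of $W$ are bounded by $CMb^{-2}$. The function $Y$ is a component of $W$ in a frame that is parallel along geodesics orthogonal to the $O(3)$-orbits, and $0<Y\le b^{-2}$. Interpolation along these geodesics gives
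$$|\nabla Y|+|A\cdot\nabla Y|\le C(1+M)^{2/3}b^{-2}\qquad\text{on }\{b\ge1\},$$
because $A\cdot\nabla Y$ is the Hessian of $Y$ in the direction $e_\tau$.

On this set $1\le|B|^2\le2$, and $A\cdot B$ is bounded. So \eqref{flowU} gives $B\cdot\nabla(b^3U)\le C(1+M)^{2/3}b$. Integrating from $b=1$, we get $U\le C(1+M)^{2/3}b^{-2}$. Both eigenvalues of $\cW$ have modulus at least $F/2$, so \eqref{dY} gives $F\le|\nabla Y|+2Y$. Altogether $M\le C(1+M)^{2/3}$.
\end{proof}

\subsection{Curvature near the axis}
We first explain how limits are taken. Four copies of $\Sigma$ form a totally geodesic cylinder in $X$. Let $\hat\Sigma$ be its universal cover. The functions $a$ and $b$ extend smoothly to $\hat\Sigma$ and are odd across their zero sets, while $U,F,Y,Z$ are even. Since $U\ge0$, the surface $\hat\Sigma$ is a Cartan-Hadamard surface, and so it cannot collapse.

The functions $a$ and $b$ solve linear equations whose coefficients $\cV,\cW$ are components of $W$. Moreover, none of our identities changes when $a$ is multiplied by a constant. We normalize $a^2+|\nabla a|^2=1$ at the base point. Then local curvature bounds, with a bound for $b$ at the base point, give smooth subsequential limits of $(\hat\Sigma,\sigma,a,b)$, however short the circle orbits are. The zeros of the limit of $a$ are limits of horizons. Lemma \ref{lem:eqs} and the strong maximum principle hold in the limit.

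\begin{lemma}\label{lem:string}
Consider a connected limit with $U,F\ge0$ and $Y>0$. If $w_1$ vanishes at one point, then
\begin{gather*}
U\equiv F\equiv0,\qquad Y=2Z,\qquad A_1=B_1,\\
\varpi_1=0,\qquad\varpi_2=B_1,\qquad\nabla\log\eta=-B_2e_2 .
\end{gather*}
\end{lemma}

\begin{proof}
At that point $U=0$. By \eqref{eqU} and the strong maximum principle $U\equiv0$, and then $F\equiv0$. The other identities follow from \eqref{alg}, \eqref{dY}, \eqref{dU} and \eqref{conn}.
\end{proof}

\begin{proposition}\label{prop:curv}
We have $|W|\le C(1+b^2)^{-1}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:decay} it suffices to bound $|W|$. Suppose that $g_i\in\cC(\gamma_i)$ and $\Lambda_i=\max|W_i|\to\infty$.

\emph{Step 1: a limit in which $\eta$ attains its maximum.} At a maximum point of $|W_i|$ we have $b\le C\Lambda_i^{-1/2}$. Rescaling by $\Lambda_i$ gives a limit with $W\neq0$, and so $Y\not\equiv0$ by \eqref{eqY}. The function $\eta$ is scale invariant. Hence, along a subsequence, the non-decreasing functions
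$$\vartheta_i(s)=\max_{\{b\le s\}}\eta_i\le1$$
satisfy $\vartheta_i(\beta_i)\ge c>0$ for some $\beta_i\to0$. By the pigeonhole principle there are $s_i\ge\beta_i$ and $R_i\to\infty$ with $R_is_i\to0$ and $\vartheta_i(R_is_i)-\vartheta_i(s_i)\to0$.

Choose $q_i$ with $b(q_i)\le s_i$ and $\eta(q_i)=\vartheta_i(s_i)$, and rescale so that $b(q_i)=1$. By Lemma \ref{lem:decay}, the components of $\{b>0\}\subset\hat\Sigma_i$ through $q_i$ subconverge. The limit is simply connected, has $\kappa=0$, and is complete for the metric $b^{-2}\sigma$. On it $\eta$ attains a positive maximum at the base point $q$. By \eqref{eqY}, $Y>0$ everywhere.

At $q$ we have $\cW B=0$ and $w_2<0$. If $B(q)\ne0$, then $w_1(q)=0$. If $B(q)=0$, then $q$ lies on a horizon, since elsewhere $A\cdot B=Z>0$. On that horizon $b'\ge0$ by Lemma \ref{lem:eta}, and $b'(q)=0$. So $b''(q)=0$, and again $w_1(q)=0$. In both cases Lemma \ref{lem:string} applies.

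\emph{Step 2: the form of the limit.} Lemma \ref{lem:string} gives $\nabla B_1=-B_1^2e_1$. So $e_1=\nabla t$, where either $B_1=0$ and $t\in\R$, or $B_1=1/t$ and $t>0$. Put $\varphi=1$ in the first case and $\varphi=t$ in the second. Then, for some constant $\mu>0$,
$$\sigma=dt^2+\varphi^2d\ell^2,\qquad a=\varphi\,\bar a(\ell),\qquad b=\varphi\, r(\ell),\qquad\eta=2\mu/r .$$
The identity $|\nabla b|^2=1-\eta$ becomes $r'^2+\varphi'^2r^2=1-2\mu/r$.

If $\varphi=1$, then $w_2=-Z$ gives $r''=\mu/r^2$, and $A\cdot B=Z$ shows that $\bar a$ is a multiple of $r'$. This limit is the product of Schwarzschild and a line. Let $J$ be the half-line on which $r'>0$.

If $\varphi=t$, then $2\mu\le r\le1$. The equation $\cV_{22}=Y$ reads $\bar a''=-(1+2\mu r^{-3})\bar a$. Let $J$ be the interval between two consecutive zeros of $\bar a$.

In both cases $\int_J|\bar a|r^{-4}d\ell<\infty$.

\emph{Step 3: a positive supersolution.} We return to the rescaled metrics $g_i$ and put $u=U+F>0$. The components of \eqref{dU} are
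\begin{equation}\label{dUcomp}
\begin{aligned}
\partial_1U+4UB_1&=-(F+U+2Z)(A_1-B_1),\\
\partial_2U&=(F-U)A_2-(F+3U)B_2 .
\end{aligned}
\end{equation}
Add \eqref{eqU} and \eqref{eqF}, and use \eqref{dUcomp} together with $A\cdot B=\kappa+Z$. The result is
\begin{multline*}
Lu+4B_1\partial_1u+8(\kappa+B_1^2+Z)u-2(F+3U)B_2^2\\
=\frac{|z|^2}{F+Z}+\frac{2(\partial_1U+4UB_1)^2}{F+U+2Z}+(U-F)(3U+F).
\end{multline*}

We claim that the right side is $o(1)u$ on compact sets. There $Z$ is bounded below. The functions $U$ and $F$ are positive and tend to zero in $C^2$, so $|\nabla U|^2+|\nabla F|^2\le o(1)u$. The function $U-F$ is even across the horizons and vanishes on them. Hence $U-F=o(1)a^2$, and $(U-F)^2A_2^2\le o(1)u$. This proves the claim. Since $F+3U\le3u$, we obtain
$$Lu+4B_1\partial_1u+\big(8B_1^2+4Y-6B_2^2-o(1)\big)u\le0 .$$

In the limit $\nabla\log Y=-2B_1e_1-3B_2e_2$, and \eqref{eqY} gives $LY=(4B_1^2+6B_2^2-3Y)Y$. Therefore $\omega=u/Y$ satisfies
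\begin{equation}\label{super}
L\omega+\big(6\nabla\log\eta+o(1)\big)\cdot\nabla\omega+\big(Y+4B_1^2-o(1)\big)\omega\le0 .
\end{equation}

\emph{Step 4: instability.} Let $\zeta$ have compact support. Multiply \eqref{super} by $\zeta^2/\omega$ and integrate against $d\mathfrak m=|a|b^2\eta^6dA_\sigma$ over the component of $\{a\ne0\}$ that corresponds to $J$. There are no boundary terms, because the weight vanishes on the horizons. Completing the square and letting $i\to\infty$, we find
$$\int(Y+4B_1^2)\zeta^2\,d\mathfrak m\le\int|\nabla\zeta|^2d\mathfrak m,\qquad d\mathfrak m=C\varphi^4|\bar a|r^{-4}\,dt\,d\ell .$$
As $J$ has finite measure, we may take $\zeta=\zeta(t)$.

For $\varphi=1$ we get $c\int\zeta^2dt\le\int\zeta'^2dt$ for all $\zeta\in C_c^\infty(\R)$, which is false. For $\varphi=t$ we get $4\int\zeta^2t^2dt\le\int\zeta'^2t^4dt$ for all $\zeta\in C_c^\infty(0,\infty)$. This is also false, since the sharp constant in this Hardy inequality is $9/4$.
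\end{proof}

\subsection{The metric on the level sets}

\begin{proposition}\label{prop:lip}
There is an equivariant bi-Lipschitz map $I:X\to S\times\R^3$ which preserves $b$, is the identity at infinity, and satisfies
$$e^{-C/(1+b^2)}\bar g_\gamma\le I_*g\le e^{C/(1+b^2)}\bar g_\gamma .$$
\end{proposition}

\begin{proof}
We have $|\nabla b|^2=1+b^2-\eta$ and $0\le\eta\le\min(1,Cb^2)$. Thus $|\nabla b|^2\ge c(1+b^2)$. The gradient flow of $b$ identifies each level surface of $b$ in $X/O(3)$ with $S$ at infinity. This defines $I$, and
$$I_*g=|\nabla b|^{-2}db^2+\gamma_b+b^2g_{S^2},\qquad b^{-2}\gamma_b\to\gamma .$$
Extend $\cW$ to $X/O(3)$ by the eigenvalue $-Z$ on $e_\tau$. Then
\begin{equation}\label{evol}
\partial_b\gamma_b=\frac{2b}{|\nabla b|^2}\big(\gamma_b-\cW|_{TS}\big).
\end{equation}
By Proposition \ref{prop:curv}, the logarithmic derivative of $\gamma_b/(1+b^2)$ is bounded by $Cb(1+b^2)^{-2}$. Now integrate from infinity.
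\end{proof}

We write $\pi:X\to S$ for the first component of $I$.

\begin{lemma}\label{lem:gauge}
On $\{b\ge b_0\}$ there is an equivariant embedding $\Psi$ into $S\times\R^3$ with
$$d(\Psi,I)\le Cb^{-2},\qquad|\nabla^k(\Psi^*\bar g_\gamma-g)|\le C_kb^{-2}.$$
Over any compact part of $S$, the constants depend only on the geometry of $\gamma$ near that part.
\end{lemma}

\begin{proof}
Fix a small radius and a smooth bump function $\psi$ at that scale. Let $\Psi(p)$ be the center of mass, for $\bar g_\gamma$, of the measure $I_*\big(\psi(d_g(p,\cdot))\,dv_g\big)$; see \cite{Ka}. This construction is equivariant.

Both $g$ and $\bar g_\gamma$ have constant curvature $-1$ up to errors that are $O(b^{-2})$ with all derivatives. So in normal coordinates at $p$ and at $I(p)$, they are $O(b^{-2})$-close in $C^k$ to the hyperbolic metric. In these coordinates $I$ distorts hyperbolic distances by $O(b^{-2})$. A point is determined in a Lipschitz way by its distances to the vertices of a simplex, so $I$ is $O(b^{-2})$-close in $C^0$ to a hyperbolic isometry.

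For hyperbolic metrics and an exact isometry, the construction returns that isometry. Differentiating the equation for the center of mass with respect to $p$ produces no derivatives of $I$. By the implicit function theorem, $\Psi$ is $O(b^{-2})$-close to the isometry in every $C^k$. This proves the estimates. For large $b$ the map $\Psi$ is then locally injective at a fixed scale and close to $I$, so it is an embedding.
\end{proof}

\begin{corollary}\label{cor:compact}
If $\gamma_i\to\gamma$ smoothly and $g_i\in\cC(\gamma_i)$, then a subsequence converges to an invariant filling $g$ of $\gamma$. That is, for suitable representatives, $g_i-\bar g_{\gamma_i}\to g-\bar g_\gamma$ in $C^{k,\alpha}_\delta$ for all $k$ and all $\delta<2$.
\end{corollary}

\begin{proof}
By Propositions \ref{prop:curv} and \ref{prop:lip}, the sets $\{b\le R\}$ have uniformly bounded geometry and diameter. So they subconverge smoothly and equivariantly. Near infinity, Lemma \ref{lem:gauge} bounds $\Psi_{i*}g_i-\bar g_{\gamma_i}$ in $C^k_2$ for all $k$, and the Arzel\`a-Ascoli theorem applies. On a fixed overlap the transition maps subconverge smoothly, so the two identifications can be patched.
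\end{proof}

\section{Propagation of the curvature inequalities}

\subsection{Families of fillings}
Let $\gamma_t$, $0\le t\le1$, be a polynomial path of admissible metrics. Let $\cM\subset\cE$ be the set of pairs $(t,g)$ with $g\in\cC(\gamma_t)$.

\begin{proposition}\label{prop:clopen}
The set $\cM$ is compact, and it is open in $\cE$.
\end{proposition}

\begin{proof}
\emph{Compactness.} By Corollary \ref{cor:compact} we only have to show that a limit lies in $\cM$. A limit has $U,F,Y\ge0$, and the inequalities are strict near infinity by Lemma \ref{lem:exp}. Equations \eqref{eqY} and \eqref{eqU} and the strong maximum principle give $Y>0$ and $U>0$. By \eqref{bdry}, $F>0$ on the horizons and on the axis. At an interior zero of $F$ we would have $\nabla F=0$ and $LF\ge0$. But there \eqref{eqF} gives
$$LF=-6ZU-UA_2^2\Big(2-\frac UZ\Big)<0,$$
since $U<2Z$. So $F>0$.

\emph{Openness.} Let $(t_0,g)\in\cM$. By Lemma \ref{lem:chart}(2), the estimates \eqref{lead} hold uniformly for all nearby fillings. So on a fixed collar they satisfy
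$$Y,Z\ge cb^{-2},\qquad Z=O(b^{-2}),\qquad U,F=O(b^{-3}),\qquad B_1^2=1+O(b^{-2}).$$
Let $\phi=b^{-4}\sqrt{\log b}$. Since $L\log b=4+b^{-2}$, both
$$L\phi+2(A+B)\cdot\nabla\phi+16\phi\quad\text{and}\quad L\phi+4B_1\partial_1\phi+8(1+B_1^2)\phi$$
equal $-\big(\frac14(\log b)^{-2}+O(b^{-2})\big)\phi$.

Fix a large $b_1$. For fillings close enough to $g$, we have $U,F,Y>0$ on $\{b\le b_1\}$ by continuity. Each of these fillings also has $U,F>0$ near infinity, by Lemma \ref{lem:exp}. Suppose that $\min(U,F)/\phi$ takes negative values. Then it attains a negative minimum $-\mu$ at a point with $b>b_1$.

If $U=-\mu\phi\le F$ at this point, then $3F(F+2Z)\ge-Cb^{-2}\mu\phi$. So \eqref{eqU} gives
$$0\ge\mu\phi\big(\tfrac14(\log b)^{-2}-Cb^{-2}\big),$$
which is false for large $b_1$.

Otherwise $F=-\mu\phi<U$, and the point is not on a horizon. There $|\nabla F|\le C|F|$, so the right side of \eqref{eqF} is at most $Cb^{-1}\big(\mu\phi+(U-F)A_2^2\big)$. We also have
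$$2Z(F+3U)+2(U-F)F=8ZF+(6Z+2F)(U-F)\ge8ZF .$$
So the left side of \eqref{eqF} is at least $\mu\phi\big(\frac14(\log b)^{-2}-Cb^{-2}\big)+2(U-F)A_2^2$. This is again impossible for large $b_1$.

Hence $U,F\ge0$. The first part of the proof makes these inequalities strict.
\end{proof}

\subsection{Large round spheres}
We need one boundary metric for which $\cC(\gamma)$ is known completely. Consider the Einstein metrics
$$g^k=dt^2+f(t)^2\gamma^k+b(t)^2g_{S^2},\qquad f(0)=b'(0)=1,\quad f'(0)=b(0)=0,$$
where $\gamma^k$ is the simply connected surface of constant curvature $k\ge0$. They exist and depend smoothly on $k$ \cite{Bo2}. With $A_1=f'/f$ and $B_1=b'/b$, they satisfy
$$(f^2b^2A_1)'=f^2b^2(4+kf^{-2}),\qquad(f^2b^2B_1)'=f^2b^2(4+b^{-2}).$$

These equations show that $A_1$ and $B_1$ are positive, and that they stay bounded above and away from zero for $t\ge1$. So $(A_1,B_1,f^{-2},b^{-2})$ tends to $(1,1,0,0)$, which is a hyperbolic sink of the system. Hence $g^k$ is conformally compact, and $\lim b/f$ is a positive smooth function of $k$. The boundary surface has curvature $k\lim(b/f)^2$, which is strictly increasing in $k$ near $k=0$.

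For small $k$ we have $kb^2<f^2$, so the equations give $B_1>A_1$. On the axis $U=Y=\frac13(1+k)$. The tensor $\cW$ has eigenvalue $U$ along $\partial_t$, and \eqref{dY} and \eqref{dU} give
$$(b^4U)'=2b^4(U+Z)(B_1-A_1),\qquad\eta'=2b^2UB_1 .$$
It follows that $F=U>0$ and $Y>0$. So for small $k>0$ the metric $g^k$ belongs to the class $\cC$.

For $g^0$ write $\eta=\chi(b)$. Then $\chi$ increases from $0$ to $\frac13$, and $b^3\chi'=2b^4U$ is increasing. Also $U+2Z=W_{2\tau}=1-A_1^2\le1$ and $U\le2Z$. Hence $U,Z\le\frac12$, and all sectional curvatures of $g^0$ are at least $-\frac32$.

\begin{proposition}\label{prop:start}
If $\gamma$ is round with sufficiently small curvature $K>0$, then $\cC(\gamma)$ consists of exactly one filling, and this filling is regular.
\end{proposition}

\begin{proof}
Existence was shown above. Let $g\in\cC(\gamma)$.

\emph{Step 1: $Y>\chi(b)/b^2$.} Put $w=\cW(B,B)/|B|^2=Y+B\cdot\nabla Y/(2|B|^2)$. The extension of $\cW$ to $X/O(3)$ has trace $-Y$, so
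\begin{equation}\label{iso}
w_1^2+w_2^2+Z^2\ge w^2+\tfrac12(Y+w)^2 ,
\end{equation}
with equality only if this extension is rotationally symmetric about $B$. Thus \eqref{eqY} gives
$$LY+2B\cdot\nabla Y+8Y+2Y^2+2w^2+(Y+w)^2\le0 .$$
Recall that $|\nabla b|^2=1+b^2-\eta$ and $Lb=5b+(2-\eta)/b$. If $\eta=\xi(b)$ is a function of $b$ alone, then the left side is $b^{-2}$ times
$$(1-\xi)\xi''+\frac{\xi\xi'}b-\frac{2\xi(1-\xi)}{b^2}+\frac{\xi'^2}2+\frac{(\xi+\frac12b\xi')^2}{b^2}+\frac{(b^3\xi')'}b .$$
This expression vanishes for $\xi=\chi$. Under $\xi(b)\mapsto\xi(sb)$, the last term is scale invariant, and the others acquire a factor $s^2$. The last term is positive for $\chi$. So the expression is non-negative for $\xi(b)=\chi(sb)$ with $0<s\le1$.

Let $v_s=Y-\chi(sb)/b^2$. Subtracting the two inequalities gives
$$Lv_s+2B\cdot\nabla v_s\le C(|v_s|+|\nabla v_s|)$$
on compact sets, including the axis. For small $s$ we have $v_s>0$. Outside a fixed compact set $v_s>0$ for all $s$, because $\eta\to\frac13(1+K)>\frac13$. By the strong maximum principle, $v_s>0$ for all $s\le1$.

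In particular $Y>\frac13$ on the axis. By \eqref{bdry}, the function $a$ satisfies $a''=(1-3Y)a$ along the axis, so it is concave there.

\emph{Step 2: as $K\to0$, the Weyl tensor converges uniformly to that of $g^0$, as a function of $b$.} By Proposition \ref{prop:curv} we need only consider bounded $b$. So take any limit of the surfaces $\hat\Sigma$, based at points of the axis. It suffices to show that $a''=0$ on the axis of the limit. Indeed, then $v_1=0$ on the axis, so $v_1\equiv0$ and equality holds in \eqref{iso}. These two facts determine $W$.

Suppose first that the base points move away from both poles. Then $a$ is a positive concave function on a complete line, so it is constant.

Suppose next that the base point is a pole. On the axis of the limit, with arclength $s$, we have $a(0)=0$ and $a'(0)=1$, and $a$ is concave. The boundary surface is now the flat plane $d\ell^2+\ell^2d\tau^2$, and $a$ is comparable to $\ell$ by Proposition \ref{prop:lip}. By the first case, the trace-free part of the right side of \eqref{evol} tends to zero as $\ell\to\infty$. Integrate \eqref{evol} and use dominated convergence. This shows that the axis is asymptotically conformal to the plane, so that $ds/a=(1+o(1))\,d\ell/\ell$. Hence
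$$\lim_{s\to\infty}a'=\lim_{\ell\to\infty}\frac{\log a}{\log\ell}=1,$$
and concavity gives $a''=0$.

\emph{Step 3: symmetry.} By Step 2, for small $K$ all sectional curvatures $K_{ij}$ of $g$ exceed $-\frac85$. For a trace-free symmetric tensor $\xi$ with eigenvalues $\xi_i$, Koiso's identity \cite{Ko} gives
$$\int\langle\Delta_E\xi,\xi\rangle\ge\int4|\xi|^2-\langle\mathring R\xi,\xi\rangle=\int8|\xi|^2+\sum_{i<j}K_{ij}(\xi_i-\xi_j)^2 .$$
Since $\sum_{i<j}(\xi_i-\xi_j)^2=5|\xi|^2$, this is positive unless $\xi=0$. On multiples of $g$ the operator is $\nabla^*\nabla+8$. So $\Delta_E$ has no kernel, even among tensors that are not invariant.

Extend a small rotation of $S$ to $X$, as a product in geodesic normal coordinates near infinity. It pulls $g$ back to a nearby filling of the same conformal infinity. By (D), the rotation extends to an isometry of $g$. Thus $g$ is invariant under $SO(3)\times O(3)$, and so $g=g^k$. Here $k$ is the value of $3Y-1$ on the axis, which is small by Step 2. Hence $k$ is determined by $K$.
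\end{proof}

\section{Proof of the main theorems}

\subsection{Compact conformal infinity}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $\mathcal B=(1-K^2)\gamma-2\nabla^2K$, regarded as an endomorphism. Under $\gamma\mapsto\lambda^{-1}\gamma$ we have
\begin{equation}\label{scale}
K\mapsto\lambda K,\qquad\mathcal B\mapsto1-\lambda^2+\lambda^2\mathcal B .
\end{equation}
So admissibility is preserved for $0<\lambda\le1$, and every invariant metric becomes admissible for small $\lambda$. Hence $\gamma$ can be joined, through admissible metrics, to a round metric to which Proposition \ref{prop:start} applies. Admissibility is an open condition, so we may take the path $\gamma_t$ to be polynomial, with $\gamma_0$ round and $\gamma_1=\gamma$.

We now use the parity argument of analytic bifurcation theory \cite{Da,BT}. Let $\Gamma\subset\cM$ be the closure of the set of regular fillings. It is compact by Proposition \ref{prop:clopen}. Near a point with $0<t<1$, the set $\cM$ is the zero set of the map $\Theta$ in Lemma \ref{lem:chart}.

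Complexify $\Theta$. The zeros at which $\partial_E\Theta$ is invertible form a smooth complex curve. Its closure is a union of irreducible components of $\{\Theta=0\}$, each of dimension one. Near the given point, the real points of each such component consist either of that point alone or of two half-arcs. So $\Gamma$ is a finite graph in which every vertex with $0<t<1$ has even degree.

By Proposition \ref{prop:start} and the implicit function theorem, $\Gamma$ has exactly one point with $t=0$, and it has degree one. The number of vertices of odd degree in a finite graph is even. Hence $\Gamma$ has a point with $t=1$, and so $\cC(\gamma)\neq\emptyset$. The curvature bound is Proposition \ref{prop:curv}.
\end{proof}

\subsection{Schwarzschild conformal infinity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conformal class of $h_S$ does not depend on $m$, so we take $m=\frac14$. With $\rho=1/r\in(0,2]$,
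$$\gamma_S=\frac{d\rho^2}\Phi+\Phi\,d\tau^2,\qquad\Phi=\rho^2-\tfrac12\rho^3 .$$
For any metric of this form, $K=-\frac12\Phi''$. The eigenvalues of $\nabla^2K$ are $\frac12\Phi'K'$ and $\Phi K''+\frac12\Phi'K'$. For $\gamma_S$ we find $K=-1+\frac32\rho$ and $\mathcal B=0$.

\emph{Step 1: approximation.} Choose a smooth even function $\psi$ with $\psi(s)=|s|^3$ for $|s|\ge1$ and $\psi(0)<0$. For small $\epsilon>0$, the function
$$\Phi_\epsilon=\rho^2-\tfrac12\epsilon^3\psi(\rho/\epsilon),\qquad-2\le\rho\le2,$$
is positive in the interior and defines a smooth metric $\gamma^\epsilon$ on $S^2$. This metric consists of two copies of a large part of $\gamma_S$, joined by a neck.

On the neck $|\rho|\le\epsilon$ we have
$$\Phi_\epsilon=O(\epsilon^2),\quad\Phi_\epsilon'=O(\epsilon),\quad K+1=O(\epsilon),\quad K'=O(1),\quad K''=O(\epsilon^{-1}).$$
So everywhere $|\mathcal B|\le C\epsilon$, $|\nabla K|\le C$ and $K\le2$. By \eqref{scale}, there are $\epsilon_j\to0$ and $\lambda_j\uparrow1$ such that $\gamma_j=\lambda_j^{-1}\gamma^{\epsilon_j}$ is admissible. By the proof of Theorem \ref{thm:compact}, we can choose $g_j\in\cC(\gamma_j)$.

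\emph{Step 2: the limit.} Take as base point the fixed point of $G$ over $\rho=2$. By Proposition \ref{prop:curv} the curvature of $g_j$ is uniformly bounded. By Proposition \ref{prop:lip} there is no collapse at the base point. So a subsequence converges, smoothly and equivariantly in the pointed sense, to a complete Einstein manifold $(X,g)$. It satisfies $U,F,Y\ge0$, $\eta\le1$ and $|W|\le C(1+b^2)^{-1}$.

The maps $I_j$ subconverge to an equivariant bi-Lipschitz homeomorphism from $X$ onto $(\R^2\times\R^3,\bar g_{\gamma_S})$. This proves (3). Since $|\nabla b|\ge c$, the flow of $\nabla b$ shows that $X$ is equivariantly diffeomorphic to $\R^2\times\R^3$.

Over each compact part of $\R^2$, the maps of Lemma \ref{lem:gauge} also subconverge. They show that $g-\bar g_{\gamma_S}\in C^k_2$ near each boundary point. By (R), $g$ is conformally compact with conformal infinity $[\gamma_S+g_{S^2}]=[h_S]$. The Bach tensor of $h_S$ vanishes, so the compactification is smooth in geodesic normal coordinates. This proves (1).

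\emph{Step 3: decay in the end.} It remains to show that $W\to0$ when $b$ stays bounded and $\pi$ tends to infinity in $\R^2$. We first prove that
\begin{equation}\label{unif}
\eta\le\tfrac13(1+K\circ\pi)+C/b .
\end{equation}
It is enough to do this for $g_j$ on $\{b\ge2\}$, with a uniform constant. There $K\circ\pi$ has Lipschitz constant $O(1/b)$. Mollifying at unit scale in the tangent spaces gives a function $\tilde K$ with
$$|\tilde K-K\circ\pi|+|\nabla\tilde K|+|L\tilde K|\le C/b .$$
By \eqref{eqeta}, the function $v=\eta-\frac13(1+\tilde K)$ satisfies $|Lv-2B\cdot\nabla v|\le C/b$. It is bounded on $\{b=2\}$ and tends to zero at infinity. On the other hand,
$$(L-2B\cdot\nabla)b^{-1}=(-1+2b^{-2}-3Y)b^{-1}\le-\tfrac12b^{-1}.$$
The maximum principle gives \eqref{unif}.

Let $\eta^*$ be the upper limit of $\eta$ on $X$ as $\pi\to\infty$, and suppose that $\eta^*>0$. Since $K\to-1$, the bounds \eqref{unif} and $\eta\le Cb^2$ show that $\eta^*$ is approached along points where $b$ is bounded above and below. Take a limit based at these points. It has no horizon, and $\eta$ attains its maximum $\eta^*$ at the base point. There $B\ne0$ and $\cW B=0$, so $B$ is parallel to $e_1$ and $w_1=0$.

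By Lemma \ref{lem:string}, the integral curve of $e_1$ through the base point is a geodesic on which $\eta\equiv\eta^*$ and $b''=b$. At the base point $b'^2=1+b^2-\eta^*\ge b^2$. So $b$ becomes arbitrarily small in one direction along this geodesic. This contradicts $\eta\le Cb^2$.

Hence $\eta^*=0$. Every limit taken at bounded $b$ with $\pi\to\infty$ therefore has $Y\equiv0$, and so $W\equiv0$ by \eqref{eqY}. This proves (2).
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:eqs}}

By definition,
$$\nabla A=\kappa\sigma-\cV-A\otimes A,\qquad\nabla B=\kappa\sigma-\cW-B\otimes B .$$
Differentiating the definitions of $Y$ and $Z$ gives \eqref{dY} and $\nabla Z=-\cV B-\cW A-Z(A+B)$. In components,
\begin{equation}\label{dZ}
\begin{aligned}
\partial_1Z&=(F-Z)B_1-\tfrac12(F+U+2Z)A_1,\\
\partial_2Z&=\tfrac12(F-U)A_2-(F+3Z)B_2 .
\end{aligned}
\end{equation}
Since $U=2Z-Y$, we obtain \eqref{dUcomp}, which is \eqref{dU}.

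On a surface, $\dv(\nabla^2a-\Delta a\,\sigma)=K_\sigma\nabla a$. As $T=(\tr\cV)\sigma-\cV$, this identity reads
\begin{equation}\label{cod}
\dv T=-TA-UA .
\end{equation}
We also note that
$$\dv A=2\kappa-2Z-|A|^2,\qquad\dv B=2\kappa+Y-Z-|B|^2 .$$

\emph{The equation for $Y$.} By \eqref{cod},
$$\dv(TB)=-TB\cdot(A+B)-U(\kappa+Z)+2\kappa Z-2(w_1^2+w_2^2)-Y(Z-Y).$$
Substituting $TB=\nabla Y+3YB$ and $U=2Z-Y$ gives \eqref{eqY}.

\emph{The equation for $U$.} Let $D=A-B$. By \eqref{alg}, $\langle T,\cW-\cV\rangle=UZ+3F(F+2Z)$. So \eqref{cod} gives
$$\dv(TD)=-TD\cdot(2A+B)-UA\cdot D+UZ+3F(F+2Z).$$
Substitute $TD=-\nabla U-U(A+3B)$. The coefficient of $U$ becomes
$$\dv(A+3B)+(A+3B)\cdot(2A+B)-A\cdot D+Z=16\kappa+10Z-3U,$$
and we obtain \eqref{eqU}.

\emph{The equation for $F$.} The two components of \eqref{cod} are
\begin{align*}
\partial_1(F+2Z)+2(F+Z)\varpi_2&=-(F+U+2Z)A_1,\\
-\partial_2F+2(F+Z)\varpi_1&=(F-U)A_2 .
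\end{align*}
Together with \eqref{dZ} they give \eqref{conn}. Thus $z=2(F+Z)\Xi$, where $\Xi=(B_1-\varpi_2)e_1+\varpi_1e_2$.

From the formulas for $\nabla A$ and $\nabla B$, and from the Gauss equation $\dv(\varpi_1e_2-\varpi_2e_1)=K_\sigma$, we get
\begin{align*}
\dv(B_1e_1)&=\kappa-w_1-B_1\Xi_1+B_2\Xi_2,\\
\dv(A_2e_2)&=\kappa-F-2Z-A_2^2-A_1B_1+A_1\Xi_1-A_2\Xi_2,\\
\dv\Xi&=-U-w_1-B_1\Xi_1+B_2\Xi_2 .
\end{align*}
The divergence of the identity $z=2(F+Z)\Xi$ is
\begin{multline*}
\Delta F+4B_1\partial_1F+4F\dv(B_1e_1)+A_2\partial_2(F-U)+(F-U)\dv(A_2e_2)\\
-2(F+Z)\dv\Xi-2\Xi\cdot\nabla(F+Z)=0 .
\end{multline*}
By \eqref{dZ}, the coefficient of $\Xi_1$ is $2(F+Z)(A_1+2B_1)-2z_1$, and that of $\Xi_2$ is $4(F+Z)B_2-2z_2$. So the terms containing $\Xi$ add up to
$$(A_1+2B_1)z_1+2B_2z_2-\frac{|z|^2}{F+Z}.$$
Inserting the definition of $z$, and $\partial_2U$ from \eqref{dUcomp}, we arrive at
\begin{multline*}
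LF+4B_1\partial_1F+8B_1^2F+2(U-F)A_2^2+(3F+U)A\cdot B+4F(\kappa-w_1)\\
+(F-U)(\kappa-F-2Z)+(F+Z)(3U+F)=\frac{|z|^2}{F+Z}.
\end{multline*}
With $A\cdot B=\kappa+Z$ and $2w_1=F+U$, this is \eqref{eqF}. \qed

\end{document}
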